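# Lower semicontinuity of the toric $g$-vector and a Hodge-theoretic formula for affine surface area

Claude

*Autonomous unpublished manuscript*

**Abstract.** The hard Lefschetz theorem and the Hodge–Riemann relations hold both for polytopes and for smooth translation-invariant valuations. We determine how the primitive parts of these structures behave under Hausdorff limits. We show that the toric $g$-numbers of a polytope are the integrals of non-negative, affinely covariant densities which are defined for all convex bodies and depend continuously on the body. Consequently, the toric $g$-vector is lower semicontinuous in the Hausdorff metric, with no bound on the number of faces. For an arbitrary convex body, the integral of the density over the floating body diverges at a rate given by the affine surface area. The positivity of the constant in this formula rests on the primitive valuations constructed by Kotrbatý and Wannerer.

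## 1. Introduction

A valuation is a function $\phi$ on convex bodies with $\phi(K\cup L)+\phi(K\cap L)=\phi(K)+\phi(L)$ whenever $K\cup L$ is convex. Valuations give rise to two graded algebras whose product comes from Minkowski addition. One is McMullen's algebra of a simple polytope [21]. The other is Alesker's space $\mathrm{Val}^\infty$ of smooth translation-invariant valuations with the Bernig–Fu convolution. Both satisfy the hard Lefschetz theorem and the Hodge–Riemann relations.

For polytopes, Karu [17] removed the assumption of simplicity by passing to combinatorial intersection cohomology. The Betti numbers are then given by Stanley's recursion [25]. For an $n$-polytope $P$ it reads
$$h(P,t)=\sum_{F\ne P}g(F,t)(t-1)^{n-1-\dim F},\qquad g(P,t)=\sum_{k\le n/2}(h_k-h_{k-1})t^k,\tag{1}$$
where $F$ runs over the faces of $P$, including the empty face, and $g(\emptyset,t)=1$. The coefficients $g_k(P)$ are the dimensions of the primitive parts. They form the toric $g$-vector.

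For smooth valuations, the Hodge–Riemann relations were proved by Kotrbatý and Wannerer [18] for Euclidean balls as reference bodies, and by Bernig, Kotrbatý, and Wannerer [5] for all smooth bodies of positive curvature. Here the primitive parts have infinite dimension. Let $B$ be the unit ball and put $(\Lambda\phi)(K)=\frac{d}{dt}\big|_{0}\phi(K+tB)$.

**Theorem 1.1** (Kotrbatý–Wannerer [18]). *Let $1\le k\le n/2$. For each $m\ge2$ there is a non-zero smooth valuation $\phi_{k,k,m}$ of degree $k$ with $\Lambda\phi_{k,k,m}=0$. It is a highest weight vector for $\mathrm{SO}(n)$ of weight $(m,2,\dots,2,0,\dots,0)$, with $k$ non-zero entries.*

Every convex body is a limit of polytopes, so it is natural to ask how these structures behave under approximation. Beyond degree one this is delicate. Van Handel [27] showed that the higher Hodge–Riemann inequalities between mixed volumes fail for general convex bodies, so they cannot be carried to the limit in the way the Alexandrov–Fenchel inequality can.

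Two conjectures of Kalai suggest that the primitive parts nevertheless retain some control in the limit.

- The first states that $g(P,t)\ge g(F,t)\,g(P/F,t)$ coefficientwise for each face $F$. It was proved by Braden and MacPherson [7] for rational polytopes and extends to all polytopes through Karu's theorem, see [6].
- The second states that $g_k\to\infty$ along polytopes converging to a $C^1$ body. It was proved by Adiprasito, Nevo, and Samper [2] for simplicial polytopes and by Adiprasito, Burens, and Nevo [1] in general. A companion statement was recently proved by Hakavuori [16].

The first statement concerns special degenerations of one polytope, and the second concerns smooth limits. We treat arbitrary limits.

### 1.1. Main results

**Theorem A.** *For every $n$-polytope $P\subset\mathbb R^n$ there is $\varepsilon>0$ such that every $n$-polytope $Q$ within Hausdorff distance $\varepsilon$ of $P$ satisfies*
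$$g_k(Q)\ge g_k(P),\qquad 0\le k\le n/2 .$$

The number of faces of $Q$ is unrestricted, and its normal fan need not refine that of $P$. Theorem A contains Kalai's first conjecture, because the join of $F$ and $P/F$ is a limit of projective images of $P$ and $g$ is multiplicative under joins. Combined with the theorem of Murai and Nevo [22], it shows that a simplicial limit of $(k-1)$-stacked polytopes is $(k-1)$-stacked for $k\le n/2$.

Theorem A follows from a local formula. Let $\mathcal C^n$ be the set of closed convex subsets of $\mathbb R^n$ that have interior points and contain no line, with the topology of local Hausdorff convergence. Let $\mathcal C^n_\bullet$ be the space of pairs $(K,x)$ with $K\in\mathcal C^n$ and $x\in\operatorname{int}K$. We will construct a Hilbert space $G^k(K)$ of primitive harmonic forms on $\operatorname{int}K$. For an orthonormal basis $(\alpha_i)$ of this space, set
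$$b_k(K,x)=\sum_i|\alpha_i(x)|^2,\qquad \beta_k(K)=\int_Kb_k(K,x)\,dx=\dim G^k(K).\tag{2}$$

**Theorem B.** *For $0\le k\le n/2$ the function $b_k\colon\mathcal C^n_\bullet\to[0,\infty)$ has the following properties.*

(a) *Covariance. $b_k(TK,Tx)\,|\det T|=b_k(K,x)$ for every invertible affine map $T$.*

(b) *Continuity. $b_k$ is continuous. In particular, $\beta_k\colon\mathcal C^n\to\mathbb N_0\cup\{\infty\}$ is lower semicontinuous.*

(c) *Polytopes. If $P$ is a polytope with $0\in\operatorname{int}P$ and polar $P^\circ$, then*
$$g_k(P^\circ)=\int_Pb_k(P,x)\,dx .$$

When the integral in (2) diverges, its leading term is a classical invariant. Let $v(K,x)$ be the smallest volume of the intersection of $K$ with a closed half-space containing $x$. For a convex body, $K_\delta=\{v(K,\cdot)\ge\delta\}$ is the convex floating body. The affine surface area is $\operatorname{as}(K)=\int_{\partial K}\kappa^{1/(n+1)}$, where $\kappa$ is the generalized Gauss curvature.

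**Theorem C.** *For $1\le k\le n/2$ there is a constant $c_{n,k}>0$ such that every convex body $K\subset\mathbb R^n$ with interior points satisfies*
$$\lim_{\delta\to0}\ \delta^{\frac{n-1}{n+1}}\int_{K_\delta}b_k(K,x)\,dx=c_{n,k}\operatorname{as}(K).$$

Thus affine surface area is a renormalized toric $g$-number, in every degree. Call a boundary point *elliptic* if the boundary has a second-order Taylor expansion there with positive definite second fundamental form.

**Corollary D.** *Let $1\le k\le n/2$, and let polytopes $P_j$ converge to a convex body $K$ with $0\in\operatorname{int}K$. Then $\liminf g_k(P_j^\circ)\ge\beta_k(K)$. Moreover, $\beta_k(K)=\infty$ if $K$ has a single elliptic point, and also for all $K$ in a dense $G_\delta$ set of convex bodies.*

### 1.2. Further discussion

We use the Kähler metric that Gromov [14] attached to a convex set by means of the logarithmic Laplace transform. Its Legendre dual is the entropic barrier of Bubeck and Eldan [8]. Our forms are double forms as in [18], or superforms in the sense of Lagerberg [19]. For other $L^2$ vanishing theorems on Hessian manifolds, see Akagawa [3].

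Continuity comes from two facts. The Laplacian has a spectral gap that depends only on $n$, and primitivity is a pointwise condition that does not depend on $K$. The proof of the gap is an infinitesimal form of the multiplication-map argument of toric geometry [13], combined with Gromov's use of bounded primitives [15]. That a gap forces harmonic kernels to converge is familiar from towers of coverings [12]. The local calculation for polytopes follows the method of Cheeger [9] and Zucker [28]. It yields as a by-product another proof of Karu's inequality $g_k\ge0$.

Our results have the following limits. They give no new inequality between mixed volumes. The number $\varepsilon$ in Theorem A is not effective, and we do not compute $c_{n,k}$. Corollary D does not contain the theorem of [1], since a $C^1$ body need not have an elliptic point. We also do not know whether the lower bound in Corollary D is always attained by some sequence.

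## 2. Convex sets and their metrics

### 2.1. The Hilbert metric

Convergence $K_j\to K$ in $\mathcal C^n$ means that $\operatorname{dist}(y,K_j)\to\operatorname{dist}(y,K)$ for all $y$. For convex bodies this is Hausdorff convergence. Compact subsets of $\operatorname{int}K$ then lie in $\operatorname{int}K_j$ for large $j$, and $1_{K_j}\to1_K$ outside $\partial K$.

We write $\Omega=\operatorname{int}K$. For $x\in\Omega$ let $\|\cdot\|_x$ be the norm with unit ball $(K-x)\cap(x-K)$. Up to a factor 2 this is the Finsler norm of the Hilbert metric, which is complete. The symbol $\asymp$ denotes equality up to bounded positive factors.

The next lemma is an affine version of Benzécri's compactness theorem.

**Lemma 2.1.** *A continuous, affinely invariant function on $\mathcal C^n_\bullet$ is bounded.*

*Proof.* By John's theorem, every pair is affinely equivalent to a pair $(K,0)$ with $B\subset K\cap(-K)\subset\sqrt nB$. By Blaschke's selection theorem, a sequence of such sets has a subsequence converging to a closed convex set $K\supset B$. If $\pm y\in K$, then $\pm ty\in\operatorname{int}K$ for $0<t<1$, and hence $|y|\le\sqrt n$. So $K$ contains no line, and the normalized pairs form a compact set. ∎

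### 2.2. The entropic barrier

For $K\in\mathcal C^n$ put
$$\psi(\xi)=\log\int_Ke^{\langle\xi,y\rangle}dy .$$
This function is finite exactly on the open convex cone $\Xi$ of those $\xi$ that are negative on all non-zero recession directions of $K$.

The probability measure on $K$ with density $e^{\langle\xi,y\rangle-\psi(\xi)}$ has barycenter $\nabla\psi(\xi)$ and covariance $\nabla^2\psi(\xi)$. The map $\nabla\psi\colon\Xi\to\Omega$ is a diffeomorphism [4, Chapter 9]. Its inverse is $\nabla u$, where $u$ is the Legendre transform of $\psi$. We equip $\Omega$ with the Riemannian metric $|w|_x^2=\nabla^2u(x)[w,w]$. Affine maps are isometries for these metrics.

We use the varentropy inequality of Nguyen and Wang: if $e^{-V}$ is a log-concave probability density on $\mathbb R^n$, then the variance of $V$ is at most $n$. As observed by Chewi [10], it gives
$$\nabla^2\psi(\xi)[\xi,\xi]\le n .\tag{3}$$

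**Proposition 2.2.**

(a) *$|w|_x\asymp\|w\|_x$ with constants depending only on $n$. In particular, $\Omega$ is complete.*

(b) *If $K_j\to K$, then $\nabla^2u_j\to\nabla^2u$ in $C^\infty_{\rm loc}(\Omega)$.*

(c) *The function $v$ is positive, finite, and continuous on $\mathcal C^n_\bullet$.*

*Proof.* (a) After an affine map we may assume $x=0$ and $\nabla^2u(0)=I$. The density $f$ of the corresponding measure is then isotropic and log-concave. Such densities satisfy $f\ge c$ on $cB$ and $f(y)\le Ce^{-c|y|}$, with constants depending only on $n$; see [20, Section 5]. The first bound gives $cB\subset K$. If $\pm w\in K$, then $f(w)f(-w)=f(0)^2$, because $f$ is an exponential on $K$. The two bounds together now bound $|w|$.

(b) Fix $x_0\in\Omega$ and a compact set $E\subset\Xi$. There is $R$ such that $\langle\xi,y-x_0\rangle\le-2$ whenever $\xi\in E$, $y\in K$, and $|y-x_0|=R$. For large $j$ the same holds on $K_j$ with $-1$ in place of $-2$. By convexity,
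$$\langle\xi,y-x_0\rangle\le-|y-x_0|/R\qquad\text{for }\xi\in E,\ y\in K_j,\ |y-x_0|\ge R.\tag{4}$$
Dominated convergence gives $\psi_j\to\psi$ in $C^\infty_{\rm loc}(\Xi)$. The claim follows from the inverse function theorem.

(c) The number $v(K,x)$ is the infimum over unit vectors $\theta$ of the volume of $\{y\in K:\langle\theta,y-x\rangle\ge0\}$. It is positive since $x$ is an interior point. This volume is finite exactly when $\theta\in\Xi$, and in that case (4) shows that it is continuous in $(K,x)$. Hence $v$ is upper semicontinuous. Lower semicontinuity follows from Fatou's lemma, applied along a convergent sequence of almost minimizing directions. ∎

## 3. Harmonic forms

Let $\mathcal A^{p,q}$ be the space of smooth $q$-forms on $\Omega$ with values in $\bigwedge^p\mathbb R^n$. We multiply such forms by letting all the $dx_j$ and all the standard basis vectors $e_j$ anticommute. Put
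$$d=\sum_jdx_j\,\frac{\partial}{\partial x_j},\qquad\omega=\sum_jdx_j\,e_j,\qquad L\alpha=\omega\alpha,\qquad\int f\omega^n=n!\int_\Omega f\,dx .$$
For $k\le n/2$, a $(k,k)$-form $\alpha$ is called *primitive* if $\omega^{n-2k+1}\alpha=0$. None of these notions depends on $K$.

The metric of §2.2 induces norms on vectors and covectors, and hence on $\mathcal A^{p,q}$. We set $\|\alpha\|^2=\int_\Omega|\alpha|_x^2\,dx$, where $dx$ is Lebesgue measure. With respect to this inner product define
$$\Delta=dd^*+d^*d,\qquad\mathcal Q(\alpha)=\|d\alpha\|^2+\|d^*\alpha\|^2 .$$
Since $\Omega$ is complete, $\Delta$ is essentially self-adjoint on compactly supported forms. Its kernel consists of all square-integrable solutions of $\Delta\alpha=0$, and these are annihilated by $d$ and $d^*$.

Let $\mathcal H^k(K)$ be the kernel in bidegree $(k,k)$, and let $G^k(K)\subset\mathcal H^k(K)$ be the subspace of primitive forms. For harmonic $\alpha$ and a compactly supported smooth function $\chi$ one has
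$$\mathcal Q(\chi\alpha)=\int_\Omega|d\chi|^2|\alpha|^2dx .\tag{5}$$

**Theorem 3.1.** *Let $K\in\mathcal C^n$.*

(a) *The spectrum of $\Delta$ lies in $\{0\}\cup[\frac1{4n},\infty)$. The kernel is trivial in bidegree $(p,q)$ unless $p=q$.*

(b) *$\Delta$ commutes with $L$ and with $L^*$. For $k\le n/2$, the map $L^{n-2k}\colon\mathcal H^k\to\mathcal H^{n-k}$ is bijective and $\mathcal H^k=G^k\oplus L\mathcal H^{k-1}$.*

*Proof.* We use the coordinates $\xi=\nabla u(x)$. In these coordinates,
$$\omega=\sum\psi_{jl}\,d\xi_l\,e_j,\qquad\langle d\xi_j,d\xi_l\rangle=\langle e_j,e_l\rangle=\psi^{jl},\qquad dx=\det(\psi_{jl})\,d\xi .$$
Consider $X=\Xi+i(\mathbb R^n/\mathbb Z^n)$ with coordinates $z=\xi+i\vartheta$ and Kähler form $\frac i2\sum\psi_{jl}\,dz_j\wedge d\bar z_l$. This manifold is complete, since it fibers over $\Omega$ by a Riemannian submersion with compact fibers.

The substitution $d\xi_j\mapsto d\bar z_j/\sqrt2$, $e_j\mapsto-i\,dz_j/\sqrt2$ identifies the complexification of $\mathcal A^{p,q}$ isometrically with the torus-invariant $(p,q)$-forms on $X$. It takes $\omega$ to the Kähler form, $d$ to $\sqrt2\,\bar\partial$, and $d'=\sum e_j\,\partial/\partial\xi_j$ to $-i\sqrt2\,\partial$.

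The Kähler identities and the Lefschetz decomposition on a complete manifold [11, Chapters VI and VIII] now give (b). They also give
$$\mathcal Q(\alpha)=\|d'\alpha\|^2+\|d'^*\alpha\|^2 .$$

To prove (a), let $\iota$ and $\iota'$ be the odd derivations with $\iota(d\xi_j)=\iota'(e_j)=\xi_j$ and $\iota(e_j)=\iota'(d\xi_j)=0$. Let $E=\sum\xi_j\,\partial/\partial\xi_j$ act on coefficients. On $(p,q)$-forms,
$$d\iota+\iota d=q+E,\qquad d'\iota'+\iota'd'=p+E .$$
By (3), both $\iota$ and $\iota'$ are contractions with vectors of length at most $\sqrt n$. Hence $\|\iota\alpha\|^2+\|\iota^*\alpha\|^2\le n\|\alpha\|^2$, and for compactly supported $\alpha$,
$$|\langle(d\iota+\iota d)\alpha,\alpha\rangle|=|\langle\iota\alpha,d^*\alpha\rangle+\langle d\alpha,\iota^*\alpha\rangle|\le\sqrt n\,\|\alpha\|\,\mathcal Q(\alpha)^{1/2}.$$
The same bound holds for $d'$ and $\iota'$. Subtracting the two identities, we obtain
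$$|p-q|\,\|\alpha\|\le2\sqrt n\,\mathcal Q(\alpha)^{1/2}.$$
This proves (a) for $p\ne q$. In bidegree $(p,p)$, the operator $d+d^*$ maps the spectral subspace of $(0,\frac1{4n})$ injectively into the corresponding subspaces in bidegrees $(p,p\pm1)$, and those are zero. ∎

Let $\mathcal E^{p}(K)$ be the complex of $\bigwedge^p\mathbb R^n$-valued forms $\alpha$ for which $\alpha$ and the distributional derivative $d\alpha$ are square integrable. By (a), $d$ has closed range. So the cohomology of $\mathcal E^p(K)$ is $\mathcal H^p(K)$, placed in degree $p$, and multiplication by $\omega$ induces $L$. By completeness, Stokes' theorem applies to the product of two such forms. Hence $\int\alpha\alpha'$ is well defined on cohomology.

## 4. Continuity

In this section we prove parts (a) and (b) of Theorem B. Objects attached to $K_j$ carry the index $j$.

**Proposition 4.1.** *Let $K_j\to K$ in $\mathcal C^n$.*

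(a) *If $\alpha_j\in G^k(K_j)$ and $\|\alpha_j\|_j\le1$, then a subsequence converges in $C^\infty_{\rm loc}(\Omega)$ to some $\alpha\in G^k(K)$ with $\|\alpha\|\le1$.*

(b) *For every $\alpha\in G^k(K)$ there are $\alpha_j\in G^k(K_j)$ with $\alpha_j\to\alpha$ in $C^\infty_{\rm loc}(\Omega)$ and $\|\alpha_j\|_j\to\|\alpha\|$.*

*Proof.* By Proposition 2.2(b), the coefficients of $\Delta_j$ converge in $C^\infty_{\rm loc}(\Omega)$ to those of $\Delta$. Interior elliptic estimates therefore hold uniformly in $j$.

(a) These estimates give a convergent subsequence. The limit is primitive and solves $\Delta\alpha=0$. Its norm is at most 1 by Fatou's lemma.

(b) By completeness there are compactly supported cutoffs $0\le\chi_R\le1$, equal to 1 on sets exhausting $\Omega$, with $|d\chi_R|\le C/R$. By (5), $\mathcal Q(\chi_R\alpha)\to0$. For fixed $R$, the numbers $\|\chi_R\alpha\|_j$ and $\mathcal Q_j(\chi_R\alpha)$ converge to their values for $K$. Hence, if $R_j\to\infty$ slowly enough, the forms $\eta_j=\chi_{R_j}\alpha$ are supported in $\operatorname{int}K_j$ and satisfy
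$$\|\eta_j\|_j\to\|\alpha\|,\qquad\mathcal Q_j(\eta_j)\to0 .$$

Let $\alpha_j$ be the harmonic projection of $\eta_j$ on $K_j$. The form $\eta_j$ is primitive and the projection commutes with $L$, so $\alpha_j\in G^k(K_j)$. By Theorem 3.1(a),
$$\|\alpha_j-\eta_j\|_j^2\le4n\,\mathcal Q_j(\eta_j)\to0 .$$
Thus the norms converge and $\alpha_j\to\alpha$ in $L^2_{\rm loc}$. The elliptic estimates upgrade this to $C^\infty_{\rm loc}$. ∎

Up to a constant, the squared norm of a primitive form is its Hodge–Riemann form. Part (b) therefore says that the Hodge–Riemann form of $K$ is a limit of those of any approximating sequence.

*Proof of Theorem B(a) and (b).* An affine map $T$ preserves $d$, $\omega$, and the pointwise norms, and it multiplies Lebesgue measure by $|\det T|$. This gives (a).

For a linear functional $\ell$ on the space of constant $(k,k)$-forms put
$$q(K,x,\ell)=\sum_i\ell(\alpha_i(x))^2=\max\{\ell(\alpha(x))^2:\alpha\in G^k(K),\ \|\alpha\|\le1\},$$
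where $(\alpha_i)$ is an orthonormal basis of $G^k(K)$. This number is finite by the elliptic estimates. As a function of $(K,x)$ it is upper semicontinuous by Proposition 4.1(a) and lower semicontinuous by Proposition 4.1(b).

Now $b_k(K,x)$ is the trace of the quadratic form $q(K,x,\cdot)$ with respect to an inner product that depends continuously on $(K,x)$. Hence $b_k$ is continuous. The lower semicontinuity of $\beta_k$ follows from (2) and Fatou's lemma. ∎

## 5. Polytopes

The goal of this section is Theorem B(c). We begin with a Poincaré lemma and then compute the local cohomology along each face.

Let $Y$ be a Riemannian manifold with a smooth positive measure and a flat vector bundle carrying an arbitrary fiber metric. Let $\mathcal E(Y)$ be the complex of bundle-valued forms $\alpha$ with $\alpha,d\alpha\in L^2$. For an open interval $I$ and $\mu\in\mathbb R$, define $\mathcal E(I\times Y)$ using the product metric, the pulled-back bundle, and the product of the measure with $e^{-\mu t}dt$.

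**Lemma 5.1.**

(a) *If $I$ is bounded, or if $I=(t_0,\infty)$ and $\mu>0$, then the pullback $\mathcal E(Y)\to\mathcal E(I\times Y)$ induces an isomorphism in cohomology.*

(b) *Let $I=(t_0,\infty)$. If $\mu<0$, or if $\mathcal E(Y)$ is acyclic, then $\mathcal E(I\times Y)$ is acyclic.*

*Proof.* Write $\alpha=a(t)+dt\,b(t)$.

For (a), fix a compact interval $J\subset I$ of positive length. Let $\pi\alpha$ be the mean of $a$ over $J$, and let $H\alpha(t)$ be the mean of $\int_{t'}^tb$ over $t'\in J$. Both operators are bounded by Young's inequality, and $dH+Hd=1-\pi$.

If $\mu<0$, the operator $H\alpha(t)=-\int_t^\infty b$ is bounded and satisfies $dH+Hd=1$.

If $\mathcal E(Y)$ is acyclic, its differential has closed range. It therefore has an $L^2$-bounded contracting homotopy $h$, and we put $H\alpha=ha-dt\,hb$.

In each case the homotopy identity is immediate for forms that are smooth in $t$ and vanish for large $t$. It extends to all of $\mathcal E(I\times Y)$ by cutting off and mollifying in $t$. ∎

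For a polytope $P$ put $\beta(P,t)=\sum_{k\le\dim P/2}\beta_k(P)t^k$, computed in the affine hull of $P$. Put $\beta(\emptyset,t)=1$, and let $\beta_k(P)=0$ outside the range of the sum.

**Proposition 5.2.** *Let $C\subset W=\mathbb R^m$ be the cone $\{s(y,1):s\ge0,\ y\in Q\}$ over an $(m-1)$-polytope $Q$. Consider the $L^2$ complex of $\bigwedge^bW$-valued forms on the part $\{s<\varepsilon\}$ of $\operatorname{int}C$, with the norms $\|\cdot\|_x$ of $C$. Its cohomology is concentrated in degree $b$. It is isomorphic to $G^b(Q)$ if $2b<m$ and vanishes otherwise.*

*Proof.* If a polyhedron is defined by inequalities $\ell_i\ge0$, then
$$\|w\|_x=\max_i\frac{|d\ell_i(w)|}{\ell_i(x)}.\tag{6}$$
Write $\hat y=(y,1)$ and $s=e^{-t}$. A positive combination of the facet functionals of $C$ equals $s$. Hence (6) gives, for $w\in\mathbb R^{m-1}$,
$$\|a\hat y+w\|_{s\hat y}\asymp s^{-1}\big(|a|+\|w\|_y\big),$$
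where the last norm is that of $Q$.

Thus the metric is comparable to the product metric on $(t_0,\infty)\times\operatorname{int}Q$. The squared norm on $\bigwedge^bW$ carries the factor $s^{-2b}$, and Lebesgue measure is $s^m\,dt\,dy$. We are therefore in the situation of Lemma 5.1 with $\mu=m-2b$.

The complex on $Y=\operatorname{int}Q$ consists of the forms $\alpha_0+\hat y\,\alpha_1$ with $\alpha_0\in\mathcal E^b(Q)$ and $\alpha_1\in\mathcal E^{b-1}(Q)$. Since $d\hat y$ is the form $\omega$ of $Q$, the differential is
$$d(\alpha_0+\hat y\,\alpha_1)=(d\alpha_0+\omega\alpha_1)-\hat y\,d\alpha_1 .$$
So $\mathcal E(Y)$ is a mapping cone. Its cohomology consists of the kernel of $L\colon\mathcal H^{b-1}(Q)\to\mathcal H^b(Q)$ in degree $b-1$ and the cokernel in degree $b$.

By Theorem 3.1(b) in dimension $m-1$, this map is injective for $2b\le m$ and surjective for $2b\ge m$. If $2b<m$, then $\mu>0$ and Lemma 5.1(a) gives $G^b(Q)$. If $2b=m$, then $\mathcal E(Y)$ is acyclic. If $2b>m$, then $\mu<0$. In the last two cases Lemma 5.1(b) applies. ∎

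*Proof of Theorem B(c).* We use induction on $n$, the case $n=0$ being trivial.

Let $\mathcal L^p$ be the complex of sheaves on the compact set $P$ whose sections over $U$ are the $\bigwedge^p\mathbb R^n$-valued forms $\alpha$ on $U\cap\Omega$ such that $\alpha$ and $d\alpha$ are square integrable near each point of $U$. Smooth functions on $\mathbb R^n$ have bounded differentials in the Hilbert metric, so these sheaves are fine. The hypercohomology of $\mathcal L^p$ is therefore the cohomology of $\mathcal E^p(P)$.

Let $x$ lie in the relative interior of a face $F$ of dimension $j$ with direction space $F_0$. Near $x$, the polytope is the product of $F_0$ and the cone $C\subset W$ over the quotient $P/F$. By (6), the norm there is comparable to the sum of a fixed norm on $F_0$ and the norm of $C$. Moreover,
$$\textstyle\bigwedge^p\mathbb R^n=\bigoplus_b\bigwedge^{p-b}F_0\otimes\bigwedge^bW .$$

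Consider neighborhoods of the form $D\times\{s<\varepsilon\}$, where $D\subset F_0$ is an open cube. We apply Lemma 5.1(a) $j$ times and then Proposition 5.2. This shows that the cohomology in degree $q$ of such a neighborhood has dimension
$$\binom j{p-q}\beta_q(P/F),$$
which is finite by induction. For $F=P$ the same formula holds by Lemma 5.1(a) alone.

These identifications are induced by pullback. They are thus compatible with shrinking the neighborhood and with moving $x$ inside the face. So the cohomology sheaves of $\mathcal L^p$ are constant along the relative interior of each face.

It follows that $\mathcal H^p(P)$ is finite-dimensional. The relative interior of a $j$-face has compactly supported Euler characteristic $(-1)^j$. Since $\mathcal E^p(P)$ has cohomology only in degree $p$, we obtain
$$(-1)^p\dim\mathcal H^p(P)=\sum_{F\ne\emptyset}(-1)^{\dim F}\sum_q(-1)^q\binom{\dim F}{p-q}\beta_q(P/F).$$
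Multiplying by $(-t)^p$ and summing over $p$ gives
$$\sum_p\dim\mathcal H^p(P)\,t^p=\sum_{F\ne\emptyset}(t-1)^{\dim F}\beta(P/F,t).$$

The face of $P^\circ$ conjugate to $F$ has dimension $n-1-\dim F$ and is combinatorially polar to $P/F$. By induction and (1), the right-hand side equals $h(P^\circ,t)$. Theorem 3.1(b) now yields $\beta_k(P)=h_k(P^\circ)-h_{k-1}(P^\circ)=g_k(P^\circ)$. ∎

*Proof of Theorem A.* Translate $P$ so that $0\in\operatorname{int}P$. If $Q_j\to P$, then $Q_j^\circ\to P^\circ$. By Theorem B,
$$\liminf g_k(Q_j)=\liminf\beta_k(Q_j^\circ)\ge\beta_k(P^\circ)=g_k(P).$$
Since these numbers are integers, the theorem follows. ∎

## 6. The ball and the paraboloid

Throughout this section $1\le k\le n/2$. Let
$$\Pi=\{(x',x_n):x_n\ge|x'|^2/2\}.$$

**Theorem 6.1.** *$G^k(\Pi)\ne0$.*

We first transfer Theorem 1.1 to harmonic forms on the ball. Write $x=(1-s)\theta$ with $|\theta|=1$. Near the boundary of $B$,
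$$\|w\|_x\asymp s^{-1}|\langle w,\theta\rangle|+s^{-1/2}|w-\langle w,\theta\rangle\theta| .\tag{7}$$

For a smooth convex body $A$ of positive curvature with support function $h_A$, put
$$\mu_A=nV(A,\cdot\,[n-1]),\qquad\tau_A=d(\nabla h_A),$$
where $V$ is the mixed volume. The $(1,1)$-form $\tau_A$ is pulled back from the sphere and takes values in $\theta^\perp$. We need the following facts from [5, Sections 2 and 3].

- Every smooth valuation of degree $n-p$ is a finite linear combination of convolution products
$$\mu_{A_1}*\dots*\mu_{A_p}=\tfrac{n!}{(n-p)!}V(A_1,\dots,A_p,\cdot\,[n-p]).$$
- If such a combination is zero, then so is the corresponding combination of the forms $\tau_{A_1}\cdots\tau_{A_p}$.
- $\Lambda\phi=\mu_B*\phi$.

**Proposition 6.2.** *$\dim G^k(B)=\infty$.*

*Proof.* We use complex coefficients. Let $\chi$ be a smooth radial function that vanishes near 0 and equals 1 near the sphere. Put $\sigma_A=d(\chi\nabla h_A)$ on $\operatorname{int}B$. This form is closed, and it is bounded by (7).

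The Jacobian of $\chi\nabla h_A$ integrates to $\operatorname{vol}A$. By polarization,
$$\int\sigma_{A_1}\cdots\sigma_{A_n}=n!\,V(A_1,\dots,A_n).\tag{8}$$

Write $\phi_{k,k,m}$ as a combination of products of $n-k$ valuations $\mu_A$. Let $\sigma_m$ be the corresponding combination of products of the forms $\sigma_A$. It is closed and square integrable, so it defines a class in $\mathcal H^{n-k}(B)$.

These classes are linearly independent. Indeed, (8) gives $\int\sigma_m\sigma_A^k=k!\,\phi_{k,k,m}(A)$ for all smooth $A$ of positive curvature, and the valuations $\phi_{k,k,m}$ have distinct weights.

Since $\mu_B*\phi_{k,k,m}=0$, the closed form $\sigma_B\sigma_m$ has compact support. If $k\ge2$, its degree as a differential form is less than $n$. If $k=1$, its integral vanishes by (8). In both cases it has a compactly supported primitive.

Furthermore, $\sigma_B-\omega=d(\chi\theta-x)$, and the vector field $\chi\theta-x$ is bounded by (7). Hence $\omega\sigma_m$ is exact in $\mathcal E^{n-k+1}(B)$. So the kernel of $L$ on $\mathcal H^{n-k}(B)$ has infinite dimension. By Theorem 3.1(b), this kernel is $L^{n-2k}G^k(B)$. ∎

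*Proof of Theorem 6.1.* Suppose that $G^k(\Pi)=0$. By Theorem 3.1, all compactly supported primitive $(k,k)$-forms $\eta$ on $\Pi$ then satisfy
$$\mathcal Q(\eta)\ge\tfrac1{4n}\|\eta\|^2 .\tag{9}$$

*A partition of unity on the ball.* Let $R$ be large. Choose smooth radial functions $f_j$, $j\ge0$, with $\sum f_j^2=1$ and $\sum|df_j|^2\le C/R^2$, such that $f_j$ is supported where $|\log s+jR|\le\frac34R$. This is possible because $|d\log s|$ is bounded.

For $j\ge1$ put $r_j=Re^{-(j-1)R/2}$. On the sphere choose finitely many functions $f_{jl}$ with $\sum_lf_{jl}^2=1$, with supports of diameter at most $2r_j$, and with $\sum_l|\nabla f_{jl}|^2\le C/r_j^2$. For $j=0$, and whenever $r_j\ge1$, we take the single function 1.

Enumerate the products $f_jf_{jl}$ as $\chi_1,\chi_2,\dots$. By (7), unit covectors of the sphere have squared length at most $Cs$. Hence
$$\sum_i\chi_i^2=1,\qquad\sum_i|d\chi_i|^2\le C/R^2,$$
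with $C$ independent of $R$. Fix $R$ so that $C/R^2\le\frac1{16n}$.

*Rescaling.* For $\chi_i=f_jf_{jl}$, rotate a point of $\operatorname{supp}f_{jl}$ to $-e_n$ and then apply the map
$$x\mapsto\big(e^{jR/2}x',\ e^{jR}(x_n+1)\big).$$
As $i\to\infty$, the images of $B$ converge to $\Pi$, while the images of $\operatorname{supp}\chi_i$ remain in a fixed compact subset of $\operatorname{int}\Pi$.

We claim that there is $i_0$ such that, for $i>i_0$, all primitive forms $\eta$ on $B$ supported in $\operatorname{supp}\chi_i$ satisfy
$$\mathcal Q(\eta)\ge\tfrac1{8n}\|\eta\|^2 .$$
The quotient $\mathcal Q(\eta)/\|\eta\|^2$ is affinely invariant. If the claim failed, the rescaled and normalized counterexamples would be bounded in the Sobolev space $H^1$, by Proposition 2.2(b) and Gårding's inequality. A subsequence would converge weakly in $H^1$ and strongly in $L^2$ to a primitive form on $\Pi$ with norm 1 and $\mathcal Q\le\frac1{8n}$. This contradicts (9).

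*Conclusion.* For $\alpha\in G^k(B)$, the claim and (5) give
$$\frac1{8n}\sum_{i>i_0}\|\chi_i\alpha\|^2\le\sum_i\mathcal Q(\chi_i\alpha)\le\frac1{16n}\|\alpha\|^2 .$$
Thus $\|\alpha\|^2\le2\int_E|\alpha|^2dx$, where $E=\bigcup_{i\le i_0}\operatorname{supp}\chi_i$ is compact. Summing over an orthonormal basis, we get
$$\dim G^k(B)\le2\int_Eb_k(B,x)\,dx<\infty .$$
This contradicts Proposition 6.2. ∎

## 7. Affine surface area

We keep the assumption $1\le k\le n/2$ and put $\gamma=\frac2{n+1}$. The function $\rho=b_kv$ on $\mathcal C^n_\bullet$ is affinely invariant and continuous, by Theorem B and Proposition 2.2(c). By Lemma 2.1 it is bounded.

The affine automorphisms
$$(x',x_n)\mapsto\big(x'+y,\ x_n+\langle y,x'\rangle+|y|^2/2\big),\qquad(x',x_n)\mapsto(\lambda x',\lambda^2x_n)$$
generate a group acting transitively on $\operatorname{int}\Pi$. So $\rho(\Pi,\cdot)$ is a constant $\rho_0$, and $\rho_0>0$ by Theorem 6.1. A direct computation gives
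$$v_0:=v(\Pi,e_n)=\frac{2^{(n+1)/2}\operatorname{vol}(B^{n-1})}{n+1}.$$
In this notation, the theorem of Schütt and Werner [24] states that for every convex body $K$ with interior points,
$$\lim_{\delta\to0}\delta^{-\gamma}\operatorname{vol}(K\setminus K_\delta)=v_0^{-\gamma}\operatorname{as}(K).\tag{10}$$

**Lemma 7.1.** *Let $0\in\operatorname{int}K$, and let $y\in\partial K$ be an elliptic point with outer unit normal $\nu$. Put $x_t=(1-t)y$. There are affine maps $T_t$ with $T_tx_t=e_n$ and $T_tK\to\Pi$ as $t\to0$. Moreover,*
$$\rho(K,x_t)\to\rho_0,\qquad v(K,x_t)\sim v_0\,\kappa(y)^{-1/2}\big(t\langle y,\nu\rangle\big)^{(n+1)/2}.$$

*Proof.* Choose affine coordinates centered at $y$ in which the tangent hyperplane is $\{x_n=0\}$, the ray from $y$ through 0 is the positive $x_n$-axis, and $x_n$ is the distance from the tangent hyperplane. Normalize the remaining coordinates so that the boundary is $x_n=|x'|^2/2+o(|x'|^2)$. This change of coordinates multiplies volume by $\kappa(y)^{1/2}$.

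With $h=t\langle y,\nu\rangle$, let $T_t$ be this change followed by $(x',x_n)\mapsto(h^{-1/2}x',h^{-1}x_n)$. Then $T_tx_t=e_n$ and $T_tK\to\Pi$, and $|\det T_t|=\kappa(y)^{1/2}h^{-(n+1)/2}$. The two limits follow from the continuity of $\rho$ and $v$. ∎

*Proof of Theorem C.* Assume $0\in\operatorname{int}K$. For small $\delta$ the convex set $K_\delta$ contains 0 in its interior. For $y\in\partial K$ let $t_\delta(y)$ be the least $t$ with $(1-t)y\in K_\delta$, and put
$$F_\delta(y)=\delta^{-\gamma}\langle y,\nu\rangle\int_0^{t_\delta(y)}(1-t)^{n-1}dt,\qquad F=v_0^{-\gamma}\kappa^{1/(n+1)} .$$
In polar coordinates, (10) says that $\int_{\partial K}F_\delta\to\int_{\partial K}F$.

By Lemma 7.1, $F_\delta\to F$ at elliptic points. At almost every other point $F=0$, by Alexandrov's differentiability theorem. Dominated convergence gives $\int(F-F_\delta)_+\to0$. Together with the convergence of the integrals, this shows that $F_\delta\to F$ in $L^1(\partial K)$.

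Now let $M(\delta)=\int_{K\setminus K_\delta}\rho(K,x)\,dx$. Then
$$\delta^{-\gamma}M(\delta)=\int_{\partial K}F_\delta\,\bar\rho_\delta ,$$
where $\bar\rho_\delta(y)$ is a weighted mean of $\rho(K,(1-t)y)$ over $0<t<t_\delta(y)$. These means are uniformly bounded, and they tend to $\rho_0$ at elliptic points. Hence
$$\delta^{-\gamma}M(\delta)\to A:=\rho_0v_0^{-\gamma}\operatorname{as}(K).$$

Since $b_k=\rho/v$, Fubini's theorem gives
$$\int_{K_\delta}b_k(K,x)\,dx=\int_\delta^\infty\frac{M(t)-M(\delta)}{t^2}\,dt=\Big(\frac{A}{1-\gamma}-A+o(1)\Big)\delta^{\gamma-1}.$$
Here we used that $M$ is bounded and that $\gamma<1$. As $1-\gamma=\frac{n-1}{n+1}$, the theorem holds with
$$c_{n,k}=\frac{2\rho_0v_0^{-\gamma}}{n-1}>0 .\qquad∎$$

*Proof of Corollary D.* The first statement is Theorem B(b) and (c).

On $\Pi$, the density $b_k=\rho_0/v$ is positive and depends only on $x_n-|x'|^2/2$. Hence $\beta_k(\Pi)=\infty$. If $K$ has an elliptic point, then Lemma 7.1, affine invariance, and lower semicontinuity give
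$$\beta_k(K)=\liminf_{t\to0}\beta_k(T_tK)\ge\beta_k(\Pi)=\infty .$$

Finally, each set $\{\beta_k>N\}$ is open. It is dense because it contains all smooth bodies of positive curvature. By Baire's theorem, the intersection of these sets is a dense $G_\delta$. ∎
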